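\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Sr}{\mathbb{S}^{\boldsymbol d}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Der}{\operatorname{Der}}

\title{Finiteness of modes for Gaussian and directional mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finiteness theorem for the critical points of mixture densities on real algebraic manifolds is proved. If the log-densities of the components are built from polynomials, quotients, square roots, and arc cosines, then each component takes only finitely many values on the critical set of the mixture. No genericity is required. It follows that every finite Gaussian mixture, with arbitrary covariance matrices, has finitely many modes. So does every finite von Mises--Fisher mixture on a sphere or a product of spheres, unless all its components are uniform on a common factor. In both cases the number of modes is explicitly bounded in terms of the dimension and the number of components. We also treat mixtures defined through the geodesic distance, where a spanning condition is needed, and show that all nonparametric maximum likelihood estimators in the Gaussian and von Mises--Fisher location models have finite support.
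\end{abstract}

\section{Introduction}

Finite mixtures arise in statistics both as models and as estimates, since a kernel density estimator is a mixture with one component per observation. Their modes define clusters and are the targets of algorithms such as mean shift (Chac\'on, 2020). Gaussian components are the usual choice on $\R^d$. On the sphere, that role is played by von Mises--Fisher (vMF) components, both in smoothing (Hall et al., 1987; Bai et al., 1988) and in clustering (Banerjee et al., 2005). Mardia and Jupp (1999) describe the richer families available on spheres and on manifolds of frames.

Counting modes is difficult beyond dimension one. A mixture of $k$ univariate Gaussians has at most $k$ modes, but in higher dimensions there can be more modes than components (Carreira-Perpi\~n\'an and Williams, 2003; Edelsbrunner et al., 2013). Ray and Lindsay (2005) located all critical points on a ridgeline manifold, and Ray and Ren (2012) showed that two components in $\R^d$ produce at most $d+1$ modes. Am\'endola et al.\ (2020) bounded the number of \emph{nondegenerate} critical points for all $d$ and $k$. Such a bound does not exclude a curve of local maxima, and they left open whether every Gaussian mixture has finitely many modes. The same difficulty is present for directional mixtures, for which exact results concern small cases, such as two von Mises components on the circle (Mardia and Sutton, 1975).

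The closest work to ours is Wang (2026), who proved that isotropic Gaussian mixtures have finitely many critical points and applied this to nonparametric maximum likelihood. The idea of using the transcendence theorem of Ax (1971) along an analytic curve of critical points is due to that paper, and we use it too. Gaussian mixtures are special in that a critical point is a rational function of the component densities evaluated at it. No such formula is available for general components on a manifold. We use Ax's theorem instead to construct a derivation that differentiates angles correctly and real exponentials with a prescribed error. A commutator identity then shows that a weighted sum of squares vanishes, which forces every component to be constant along the curve.

We make three contributions. The first is a structure theorem for the critical set of a mixture on a real algebraic manifold. It holds for all parameter values and covers, among others, Gaussian, vMF, Fisher--Bingham, and matrix Fisher components. The second is the finiteness of the set of modes for three families: Gaussian mixtures with unrestricted covariances, which answers the question of Am\'endola et al.\ (2020) in full; vMF mixtures on products of spheres; and, under a spanning condition, intrinsic normal mixtures on the same spaces. The last family requires a companion theorem on Fr\'echet functions. The third contribution is the finiteness of the support of every nonparametric maximum likelihood estimator in the heteroscedastic Gaussian and vMF location models.

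Section \ref{sec:mix} introduces the mixtures. Section \ref{sec:crit} states the general results, and Section \ref{sec:modes} specializes them to the three families. Section \ref{sec:npmle} gives the application to maximum likelihood, and Section \ref{sec:dis} discusses what remains open. All proofs are in Appendix \ref{sec:proofs}.

\section{Mixtures}\label{sec:mix}

Let $M\subset\R^p$ be a smooth submanifold. After absorbing weights and normalizing constants into the exponents, a mixture of $k$ positive densities on $M$ can be written as
\begin{align}
f(x)=\sum_{i=1}^k e^{q_i(x)},\qquad q:=(q_1,\ldots,q_k)^\top. \label{eq:mix}
\end{align}
A \emph{mode} is a local maximizer of $f$ on $M$, strict or not. For a differentiable function $h$, we write $\Crit(h)$ for the set of critical points of its restriction to $M$.

The \emph{Gaussian mixtures} have $M=\R^d$ and
\begin{align}
q_i(x)=a_i-\tfrac12(x-\mu_i)^\top\Sigma_i^{-1}(x-\mu_i), \label{eq:gauss}
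\end{align}
with $a_i\in\R$, $\mu_i\in\R^d$, and $\Sigma_i$ positive definite.

The other two families are defined on the polysphere $\Sr:=\Sp^{d_1}\times\cdots\times\Sp^{d_r}$, where $r,d_1,\ldots,d_r\geq1$. Its points are written $x=(x_1,\ldots,x_r)$. Given centers $\mu_{ij}\in\Sp^{d_j}$ and concentrations $\kappa_{ij}\geq0$, the \emph{vMF mixtures} have
\begin{align}
q_i(x)=a_i+\sum_{j=1}^r\kappa_{ij}\,\mu_{ij}^\top x_j. \label{eq:vmf}
\end{align}
Given scales $\sigma_{ij}>0$, the \emph{intrinsic normal mixtures} (see Pennec, 2006) have
\begin{align}
q_i(x)=a_i-\sum_{j=1}^r\frac{\arccos^2(\mu_{ij}^\top x_j)}{2\sigma_{ij}^2}. \label{eq:int}
\end{align}
Taking the observations as centers gives the corresponding kernel density estimators, with fixed or observation-dependent bandwidths.

\section{Critical points}\label{sec:crit}

\subsection{Main results}

For an open set $U\subset\R^p$, let $\mathcal A(U)$ be the smallest algebra of real functions on $U$ that contains the polynomials and is closed under the operations
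\[
h\mapsto 1/h\ \ (h\neq0\text{ on }U),\qquad h\mapsto\sqrt h\ \ (h>0\text{ on }U),\qquad h\mapsto\arccos h\ \ (|h|<1\text{ on }U).
\]
Its elements are real analytic. We work under two assumptions.
\begin{enumerate}[label=\textbf{A\arabic*}.,ref=\textbf{A\arabic*}]
\item There are an open semialgebraic set $U\subset\R^p$ and a polynomial map $g$ such that $M=\{x\in U:g(x)=0\}$. At every $x\in M$, the tangent space is the kernel of the Jacobian matrix $J_g(x)$. \label{A1}
\item The exponents $q_1,\ldots,q_k$ belong to $\mathcal A(U)$. \label{A2}
\end{enumerate}

Euclidean spaces, polyspheres, Stiefel manifolds, rotation groups, and their products satisfy \ref{A1}. Polynomial exponents satisfy \ref{A2}. These include \eqref{eq:gauss}, \eqref{eq:vmf}, the Fisher--Bingham and matrix Fisher families, and the multivariate von Mises models on the torus. The exponents \eqref{eq:int} satisfy \ref{A2} on the set where $|\mu_{ij}^\top x_j|<1$ for all $i$ and $j$.

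\begin{theorem}[Structure of the critical set]\label{thm:main}
Under \ref{A1}--\ref{A2}, the set $Z:=q(\Crit(f))\subset\R^k$ is finite, and
\begin{align}
\Crit(f)=\bigcup_{c\in Z}\bigg[\{x\in M:q(x)=c\}\cap\Crit\bigg(\sum_{i=1}^k e^{c_i}q_i\bigg)\bigg]. \label{eq:structure}
\end{align}
\end{theorem}

A curve of critical points can therefore occur only where all the components are constant. It cannot result from the growth of some components compensating for the decay of others.

\begin{corollary}[Finiteness criterion]\label{cor:criterion}
Under \ref{A1}--\ref{A2}, $\Crit(f)$ is finite if either of the following holds:
\begin{enumerate}[label=(\roman*)]
\item the map $q:M\to\R^k$ has finite fibers;
\item every linear combination of $q_1,\ldots,q_k$ with positive coefficients has finitely many critical points.
\end{enumerate}
\end{corollary}

For example, (i) holds for a matrix Fisher mixture whose parameter matrices span the ambient matrix space.

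\begin{remark}
The weights must be positive. The function $(e^{x}-e^{y})^2e^{-(x^2+y^2)/2}$ is a signed combination of three Gaussian densities, and every point of the diagonal is critical for it. Also, logarithms cannot be added to $\mathcal A(U)$, since $e^{\log x}+e^{\log(1-x)}$ is constant on $(0,1)$.
\end{remark}

\subsection{Fr\'echet functions}

For the exponents \eqref{eq:int}, the linear combinations in \eqref{eq:structure} are, up to sign and an additive constant, weighted sums of squared geodesic distances. The next result controls their critical points.

\begin{theorem}[Critical points of spherical Fr\'echet functions]\label{thm:frechet}
Let $\mu_1,\ldots,\mu_k\in\Sp^d$ and $w_1,\ldots,w_k>0$. On $M=\Sp^d\setminus\{\pm\mu_1,\ldots,\pm\mu_k\}$, consider
\[
\Phi(x):=\sum_{i=1}^k w_i\arccos^2(\mu_i^\top x).
\]
Then the map $x\mapsto(\mu_1^\top x,\ldots,\mu_k^\top x)$ takes finitely many values on $\Crit(\Phi)$.
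\end{theorem}

\section{Modes}\label{sec:modes}

\subsection{Gaussian mixtures}

Once the modes are known to be isolated, a perturbation argument extends the bound of Am\'endola et al.\ (2020) to all of them, degenerate or not.

\begin{theorem}[Modes of Gaussian mixtures]\label{thm:gauss}
Every mixture of $k$ Gaussian densities on $\R^d$ has finitely many critical points. It has at most $2^{d+\binom k2}(5+3d)^k$ modes.
\end{theorem}

\subsection{vMF mixtures on the polysphere}

Here the critical set can be infinite. For instance, an equally weighted mixture of two antipodal vMF densities on $\Sp^2$ with the same positive concentration is minimal along the equator. The modes behave better.

\begin{theorem}[Modes of vMF mixtures]\label{thm:vmf}
Let $f$ have exponents \eqref{eq:vmf}. Then $f$ has finitely many modes if and only if $\max_i\kappa_{ij}>0$ for every $j=1,\ldots,r$. In that case, it has at most
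\[
2^{N+\binom k2}(2N+1)^k
\]
modes, where $N:=\sum_{j=1}^r(d_j+2)$.
\end{theorem}

In particular, the vMF kernel density estimator has finitely many modes for every sample and all bandwidths.

\subsection{Intrinsic normal mixtures on the polysphere}

\begin{theorem}[Modes of intrinsic normal mixtures]\label{thm:int}
Let $f$ have exponents \eqref{eq:int}. The array $(\mu_{ij}^\top x_j)_{i,j}$ takes finitely many values as $x$ ranges over the modes of $f$. If, for every $j$, the centers $\mu_{1j},\ldots,\mu_{kj}$ span a subspace of dimension at least $d_j$, then $f$ has finitely many modes.
\end{theorem}

\begin{remark}
The spanning condition cannot be dropped. Take two antipodal components on $\Sp^2$ with equal weights and common scale $\sigma$. At colatitude $\theta$, the density is proportional to $e^{-\theta^2/(2\sigma^2)}+e^{-(\pi-\theta)^2/(2\sigma^2)}$. At $\theta=\pi/2$ its first derivative vanishes, and its second derivative is negative if $\sigma>\pi/2$. The whole equator then consists of modes.
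\end{remark}

\section{Application to nonparametric maximum likelihood}\label{sec:npmle}

Let $X_1,\ldots,X_n$ be observations, and let $\ell_i(\mu)$ be the likelihood of the location $\mu$ given $X_i$. We consider two models. In the first, $\mu\in\R^d$ and $X_i$ is Gaussian with mean $\mu$ and known positive definite covariance $\Sigma_i$. In the second, $\mu,X_i\in\Sr$ and $\ell_i(\mu)\propto\exp(\sum_j\kappa_{ij}X_{ij}^\top\mu_j)$, with known $\kappa_{ij}>0$.

A nonparametric maximum likelihood estimator is a probability measure $G$ that maximizes $\sum_i\log\int\ell_i\,\mathrm dG$. Lindsay (1983) showed that some maximizer is finitely supported. Since the maximizer need not be unique, this leaves the others undetermined. The next result extends the application in Wang (2026) to these two models.

\begin{corollary}[Support of the maximizers]\label{cor:npmle}
In either model and for every sample, there is a finite set that supports all nonparametric maximum likelihood estimators. Its size obeys the bound of Theorem \ref{thm:gauss} or Theorem \ref{thm:vmf}, respectively, with $k=n$.
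\end{corollary}

\section{Discussion}\label{sec:dis}

Theorem \ref{thm:main} reduces the finiteness of the critical set of a mixture to a question about linear combinations of its log-densities. For Gaussian components that question is elementary, and for vMF components it becomes so when only modes are considered. For intrinsic normal components it is answered by Theorem \ref{thm:frechet}.

Two problems are not settled here. The first is the maximal number of modes. Our numerical bounds come from fewnomial theory and are unlikely to be sharp. The second is the case of components whose log-densities contain real logarithms, such as Student densities and intrinsic normal densities on hyperbolic space. Our proof separates the exponents from the angles by taking real parts, and this separation is unavailable for those families.

\appendix
\section{Proofs}\label{sec:proofs}

The two main theorems rely on the following published results.

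\medskip\noindent\textbf{Analytic cell decomposition} (van den Dries and Miller, 1994). Every subset of $\R^p$ that is definable in $\R_{\mathrm{an},\exp}$, the real field with restricted analytic functions and the exponential, is a finite union of connected real analytic submanifolds.

\medskip\noindent\textbf{Ax's theorem} (Ax, 1971, Theorem 3). Let $K$ be a field of characteristic zero, $\Delta$ a set of derivations of $K$, and $C$ their common kernel. Let $\zeta_1,\ldots,\zeta_m\in K$ be linearly independent over $\Q$ modulo $C$. Let $v_1,\ldots,v_m\in K\setminus\{0\}$ satisfy $Dv_l/v_l=D\zeta_l$ for all $l$ and all $D\in\Delta$. Then
\[
\operatorname{trdeg}_C C(\zeta_1,\ldots,\zeta_m,v_1,\ldots,v_m)\geq m+\operatorname{rank}(D\zeta_l)_{D\in\Delta,\,l\leq m}.
\]

\medskip
Fix an open interval $I$. Let $\K$ be the fraction field of the ring of complex-valued real analytic functions on $I$, and let $\Der$ be the set of $\C$-linear derivations of $\K$. This set is a vector space over $\K$ and is closed under the commutator $[D_1,D_2]:=D_1D_2-D_2D_1$. It contains $\partial:=\mathrm d/\mathrm dt$, whose kernel is $\C$. We also write $\dot\zeta$ for $\partial\zeta$. A direct computation gives
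\begin{align}
D_1\Big(\frac{D_2v}{v}\Big)-D_2\Big(\frac{D_1v}{v}\Big)=\frac{[D_1,D_2]v}{v},\qquad v\in\K\setminus\{0\}. \label{eq:closed}
\end{align}

Elements of $\Der$ obey the chain rule for rational functions, but they need not obey it for the exponential. The following form of Ax's theorem says that the error can be prescribed.

\begin{lemma}\label{lem:der}
Let $V$ be a finite-dimensional $\Q$-vector space of complex-valued analytic functions on $I$. Let $\psi:V\to\K$ be $\Q$-linear and vanish on the constant functions in $V$. Then there is $D\in\Der$ such that
\begin{align}
De^{\zeta}=e^{\zeta}\{D\zeta+\psi(\zeta)\}\qquad\text{for all }\zeta\in V. \label{eq:defect}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:der}]
For any $D\in\Der$, the map $\zeta\mapsto De^\zeta/e^\zeta-D\zeta$ is additive, hence $\Q$-linear, and it vanishes on constants. It is thus enough to obtain \eqref{eq:defect} for a basis $\zeta_1,\ldots,\zeta_m$ of $V$ modulo constants. Put $v_l:=e^{\zeta_l}$, and let $\tau$ be the transcendence degree of $\C(\zeta_1,\ldots,\zeta_m,v_1,\ldots,v_m)$ over $\C$. Consider the $\K$-linear subspace
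\[
E:=\big\{\big((D\zeta_l)_{l\leq m},\,(Dv_l/v_l)_{l\leq m}\big):D\in\Der\big\}\subset\K^m\times\K^m.
\]
Some $\tau$ of the elements $\zeta_l,v_l$ are algebraically independent over $\C$. In characteristic zero, there are derivations of $\K$ taking arbitrarily prescribed values on algebraically independent elements. Hence $\dim E\geq\tau$.

Let $\Delta$ be the subspace of those $D\in\Der$ with $Dv_l/v_l=D\zeta_l$ for all $l$. It contains $\partial$, so its common kernel is $\C$. The linear map $E\to\K^m$, $(a,b)\mapsto b-a$, has a kernel of dimension $\rho:=\operatorname{rank}(D\zeta_l)_{D\in\Delta,\,l\leq m}$. By Ax's theorem, its image has dimension at least $\tau-\rho\geq m$. The map is therefore onto, and its image contains $(\psi(\zeta_l))_{l\leq m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce the statement to one about curves, and then study the derivations along a curve.

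\textit{Reduction to curves}. The arc cosine is the inverse of the restriction of the cosine to $[0,\pi]$. Hence the functions in $\mathcal A(U)$ and their partial derivatives are definable in $\R_{\mathrm{an},\exp}$, and so is $\Crit(f)$. This set is then a finite union of connected analytic submanifolds. If $q$ were not constant on one of them, that submanifold would contain an analytic arc on which $q$ is not constant. To prove that $Z$ is finite, it therefore suffices to show that $z:=q\circ\gamma$ is constant for every analytic curve $\gamma:I\to\Crit(f)$.

\textit{Chain rule}. Fix a construction of $q_1,\ldots,q_k$ from polynomials by finitely many of the operations defining $\mathcal A(U)$. Let $\Theta$ be the finite set of real functions $\arccos(h\circ\gamma)$, where $h$ ranges over the arguments of the arc cosines in this construction. Define
\[
\mathfrak D:=\{D\in\Der:De^{\ii\theta}=\ii e^{\ii\theta}D\theta\text{ for all }\theta\in\Theta\}.
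\]
Then $\partial\in\mathfrak D$, and $\mathfrak D$ is closed under commutators by \eqref{eq:closed}. We claim that every function $h$ in the construction satisfies
\begin{align}
D(h\circ\gamma)=\nabla h(\gamma)^\top D\gamma,\qquad D\in\mathfrak D, \label{eq:chain}
\end{align}
where $\nabla$ is the gradient in $\R^p$ and $D$ acts on vectors componentwise.

This is clear for polynomials, and it is preserved by sums, products, and reciprocals. If $s=\sqrt{h\circ\gamma}$, then $2sDs=D(h\circ\g amma)$, which gives \eqref{eq:chain} for $\sqrt h$. If $\theta=\arccos(h\circ\gamma)$, apply $D$ to $(e^{\ii\theta}+e^{-\ii\theta})/2=h\circ\gamma$. Since $D\in\mathfrak D$, this yields $-\sin\theta\,D\theta=D(h\circ\gamma)$, with $\sin\theta=\{1-(h\circ\gamma)^2\}^{1/2}>0$. This gives \eqref{eq:chain} for $\arccos h$, and the claim follows by induction.

\textit{Criticality}. By \ref{A1}, the matrix $J_g(\gamma(t))$ has constant rank on $I$. Since $\gamma(t)$ is critical, appending the row $\nabla f(\gamma(t))^\top$ does not increase this rank. Comparing minors shows that the same holds over the field $\K$. Thus $\nabla f(\gamma)^\top$ is a $\K$-linear combination of the rows of $J_g(\gamma)$.

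Applying any $D\in\Der$ to $g(\gamma)=0$ gives $J_g(\gamma)D\gamma=0$, and therefore $\nabla f(\gamma)^\top D\gamma=0$. As $\nabla f=\sum_ie^{q_i}\nabla q_i$, it follows from \eqref{eq:chain} that
\begin{align}
\sum_{i=1}^k e^{z_i}Dz_i=0\qquad\text{for all }D\in\mathfrak D. \label{eq:oneform}
\end{align}

\textit{Commutator identity}. Apply Lemma \ref{lem:der} to the $\Q$-span of $z_1,\ldots,z_k$ and $\{\ii\theta:\theta\in\Theta\}$, with $\psi(\zeta):=\operatorname{Re}\dot\zeta$. The functions $z_i$ and $\theta$ are real, so $\psi(\ii\theta)=0$ and $\psi(z_i)=\dot z_i$. The resulting derivation $D$ thus belongs to $\mathfrak D$ and satisfies
\[
De^{z_i}=e^{z_i}(Dz_i+\dot z_i).
\]
Using \eqref{eq:oneform} for the three derivations $\partial$, $D$, and $[D,\partial]$, we obtain
\begin{align*}
0&=D\bigg(\sum_i e^{z_i}\dot z_i\bigg)-\partial\bigg(\sum_i e^{z_i}Dz_i\bigg)-\sum_i e^{z_i}[D,\partial]z_i\\
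&=\sum_i\big\{(De^{z_i})\dot z_i-e^{z_i}\dot z_iDz_i\big\}
=\sum_i e^{z_i}\dot z_i^{\,2}.
\end{align*}
The terms of the last sum are nonnegative real functions on $I$. Hence every $\dot z_i$ vanishes, and $Z$ is finite.

Finally, at a point where $q(x)=c$, the gradients of $f$ and $\sum_ie^{c_i}q_i$ coincide. This proves \eqref{eq:structure}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:criterion}]
Either condition makes each of the finitely many sets in \eqref{eq:structure} finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frechet}]
As in the proof of Theorem \ref{thm:main}, it suffices to show that the functions $\theta_i:=\arccos(\mu_i^\top\gamma)$ are constant for every analytic curve $\gamma:I\to\Crit(\Phi)$. These functions are analytic and take values in $(0,\pi)$.

For $D\in\Der$, set $\beta_i(D):=De^{\ii\theta_i}/(\ii e^{\ii\theta_i})$, so that $\beta_i(\partial)=\dot\theta_i$. Applying $D$ to $\cos\theta_i=\mu_i^\top\gamma$ and to $\gamma^\top\gamma=1$ gives
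\[
-\sin\theta_i\,\beta_i(D)=\mu_i^\top D\gamma,\qquad\gamma^\top D\gamma=0.
\]
Criticality means that $b:=\sum_iw_i\theta_i\mu_i/\sin\theta_i$ satisfies $b=(b^\top\gamma)\gamma$. Hence $b^\top D\gamma=0$, that is,
\begin{align}
\sum_{i=1}^k w_i\theta_i\beta_i(D)=0\qquad\text{for all }D\in\Der. \label{eq:oneform2}
\end{align}

Apply Lemma \ref{lem:der} to the $\Q$-span of $\ii\theta_1,\ldots,\ii\theta_k$, now with $\psi(\zeta):=\dot\zeta$. The resulting derivation satisfies $\beta_i(D)=D\theta_i+\dot\theta_i$. By \eqref{eq:closed}, $D\beta_i(\partial)-\partial\beta_i(D)=\beta_i([D,\partial])$. Using \eqref{eq:oneform2} for $\partial$, $D$, and $[D,\partial]$, we find
\begin{align*}
0&=D\bigg(\sum_iw_i\theta_i\beta_i(\partial)\bigg)-\partial\bigg(\sum_iw_i\theta_i\beta_i(D)\bigg)-\sum_iw_i\theta_i\beta_i([D,\partial])\\
&=\sum_iw_i\dot\theta_i\{D\theta_i-\beta_i(D)\}
=-\sum_iw_i\dot\theta_i^{\,2}.
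\end{align*}
Therefore every $\theta_i$ is constant.
\end{proof}

The numerical bounds use a standard perturbation argument.

\begin{lemma}\label{lem:tilt}
Let $f$ be a smooth positive function with finitely many modes on a submanifold $M\subset\R^p$. Then there is $u\in\R^p$ such that $f_u(x):=e^{u^\top x}f(x)$ has only nondegenerate critical points and at least as many modes as $f$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:tilt}]
A mode that is not strict is a limit of other modes, so all modes of $f$ are strict. Choose disjoint closed coordinate balls around them such that $f$ is smaller on the boundary of each ball than at its center. For small $u$, the same inequalities hold for $f_u$, which then has a mode inside each ball. By Sard's theorem, $\log f(x)+u^\top x$ is a Morse function on $M$ for almost every $u$ (Guillemin and Pollack, 1974, Section 1.7). Taking the exponential preserves critical points and their nondegeneracy.
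\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
A combination of the exponents \eqref{eq:gauss} with positive coefficients is a strictly concave quadratic function, so it has exactly one critical point. Corollary \ref{cor:criterion}(ii) gives finiteness.

The function $f_u$ of Lemma \ref{lem:tilt} is again proportional to a mixture of $k$ Gaussian densities. Am\'endola et al.\ (2020) proved that such a mixture has at most $2^{d+\binom k2}(5+3d)^k$ nondegenerate critical points. This gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vmf}]
If $\kappa_{1j}=\cdots=\kappa_{kj}=0$ for some $j$, then $f$ does not depend on $x_j$ and has infinitely many global maximizers. Assume from now on that this happens for no $j$.

\textit{Finiteness}. For $c\in Z$, put $b_j(c):=\sum_ie^{c_i}\kappa_{ij}\mu_{ij}$. Let $x$ be a mode and $c=q(x)$. By \eqref{eq:structure}, each $b_j(c)$ is a scalar multiple of $x_j$. We claim that $b_j(c)\neq0$.

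Suppose that $b_j(c)=0$. Replacing $x_j$ by $v\in\R^{d_j+1}$ in $f(x)$ gives
\[
\sum_i e^{c_i}e^{s_i(v)},\qquad s_i(v):=\kappa_{ij}\mu_{ij}^\top(v-x_j).
\]
Since $\sum_ie^{c_i}s_i(v)=b_j(c)^\top(v-x_j)=0$, this value exceeds $f(x)$ by
\[
\sum_i e^{c_i}\{e^{s_i(v)}-1-s_i(v)\}\geq0,
\]
with equality only if every $s_i(v)$ is zero. As $x$ is a mode, all the affine functions $s_i$ vanish on a neighborhood of $x_j$ in $\Sp^{d_j}$. Such a neighborhood lies in no affine hyperplane, so $\kappa_{ij}=0$ for all $i$. This contradiction proves the claim.

It follows that $x_j=\pm b_j(c)/\|b_j(c)\|$ for every $j$. Since $Z$ is finite, so is the set of modes.

\textit{Bound}. Let $p=\sum_j(d_j+1)$. The function in Lemma \ref{lem:tilt} has the form $f_u(x)=\sum_ie^{a_i}y_i$, where $y_i=e^{\eta_i^\top x}$ and $\eta_i=(\eta_{i1},\ldots,\eta_{ir})\in\R^p$. Its critical points correspond to the solutions $(x,\lambda)\in\R^{p+r}$ of
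\[
\sum_{i=1}^k e^{a_i}y_i\eta_{ij}-\lambda_jx_j=0,\qquad\|x_j\|^2-1=0,\qquad j=1,\ldots,r.
\]
Up to scaling of rows, the Jacobian of this system is the bordered Hessian. It is nonsingular at every solution because the critical points are nondegenerate. There are $N=p+r$ equations, each of degree two in $(x,\lambda,y)$.

Khovanskii (1991, Chapter 1) considers $N$ equations in $N$ real unknowns that are polynomial, of degrees $m_1,\ldots,m_N$, in the unknowns and in $k$ exponentials of linear forms. The number of their nondegenerate solutions is at most
\[
2^{\binom k2}\bigg(\prod_{l=1}^N m_l\bigg)\bigg(1+\sum_{l=1}^N m_l\bigg)^k.
\]
Setting $m_l=2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Let $P_j:=\{\pm\mu_{1j},\ldots,\pm\mu_{kj}\}$. Partition $\Sr$ into finitely many products, in each of which the $j$th factor is either $\Sp^{d_j}\setminus P_j$ or a single point of $P_j$. Call the factors of the first kind \emph{free}. A mode of $f$ is a critical point of the restriction of $f$ to the product that contains it. It suffices to treat one product with at least one free factor.

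As a function of the free factors, this restriction satisfies \ref{A1}--\ref{A2}. By Theorem \ref{thm:main}, there is a finite set $Z$ such that each of its critical points is critical for $\sum_ie^{c_i}q_i$, for some $c\in Z$. This combination is a sum of functions of one factor each. Hence, for each free $j$, the point $x_j$ is critical for
\[
v\mapsto\sum_{i=1}^k\frac{e^{c_i}}{\sigma_{ij}^2}\arccos^2(\mu_{ij}^\top v)
\]
on $\Sp^{d_j}\setminus P_j$. By Theorem \ref{thm:frechet}, there are finitely many possibilities for $(\mu_{ij}^\top x_j)_{i\leq k}$ for each $c$. This proves the first statement.

Under the spanning condition, these inner products confine $x_j$ to an affine subspace of dimension at most one. Such a subspace meets the sphere in at most two points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:npmle}]
We use the optimality condition of Lindsay (1983). By strict concavity of the logarithm, the fitted values $L_i:=\int\ell_i\,\mathrm dG>0$ are the same for all maximizers $G$. Define
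\[
\Psi(\mu):=\frac1n\sum_{i=1}^n\frac{\ell_i(\mu)}{L_i}.
\]
Differentiating the log-likelihood along $(1-s)G+s\delta_\mu$ at $s=0$ shows that $\Psi(\mu)\leq1$ for every $\mu$. Also, $\int\Psi\,\mathrm dG=1$. Every maximizer is therefore supported on $\{\Psi=1\}$, the set of global maximizers of $\Psi$. Since $\Psi$ is proportional to a Gaussian or vMF mixture with $n$ components, Theorem \ref{thm:gauss} or Theorem \ref{thm:vmf} applies.
\end{proof}

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Am\'endola, C., Engstr\"om, A., and Haase, C. (2020). Maximum number of modes of Gaussian mixtures. \emph{Inf. Inference}, 9(3):587--600.
\item Ax, J. (1971). On Schanuel's conjectures. \emph{Ann. of Math.}, 93(2):252--268.
\item Bai, Z. D., Rao, C. R., and Zhao, L. C. (1988). Kernel estimators of density function of directional data. \emph{J. Multivariate Anal.}, 27(1):24--39.
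\item Banerjee, A., Dhillon, I. S., Ghosh, J., and Sra, S. (2005). Clustering on the unit hypersphere using von Mises--Fisher distributions. \emph{J. Mach. Learn. Res.}, 6:1345--1382.
\item Carreira-Perpi\~n\'an, M. \'A. and Williams, C. K. I. (2003). On the number of modes of a Gaussian mixture. In \emph{Scale Space Methods in Computer Vision}, pages 625--640. Springer.
\item Chac\'on, J. E. (2020). The modal age of statistics. \emph{Int. Stat. Rev.}, 88(1):122--141.
\item van den Dries, L. and Miller, C. (1994). On the real exponential field with restricted analytic functions. \emph{Israel J. Math.}, 85:19--56.
\item Edelsbrunner, H., Fasy, B. T., and Rote, G. (2013). Add isotropic Gaussian kernels at own risk: more and more resilient modes in higher dimensions. \emph{Discrete Comput. Geom.}, 49(4):797--822.
\item Guillemin, V. and Pollack, A. (1974). \emph{Differential Topology}. Prentice-Hall.
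\item Hall, P., Watson, G. S., and Cabrera, J. (1987). Kernel density estimation with spherical data. \emph{Biometrika}, 74(4):751--762.
\item Khovanskii, A. G. (1991). \emph{Fewnomials}. American Mathematical Society.
\item Lindsay, B. G. (1983). The geometry of mixture likelihoods: a general theory. \emph{Ann. Statist.}, 11(1):86--94.
\item Mardia, K. V. and Jupp, P. E. (1999). \emph{Directional Statistics}. Wiley.
\item Mardia, K. V. and Sutton, T. W. (1975). On the modes of a mixture of two von Mises distributions. \emph{Biometrika}, 62(3):699--701.
\item Pennec, X. (2006). Intrinsic statistics on Riemannian manifolds: basic tools for geometric measurements. \emph{J. Math. Imaging Vision}, 25(1):127--154.
\item Ray, S. and Lindsay, B. G. (2005). The topography of multivariate normal mixtures. \emph{Ann. Statist.}, 33(5):2042--2065.
\item Ray, S. and Ren, D. (2012). On the upper bound of the number of modes of a multivariate normal mixture. \emph{J. Multivariate Anal.}, 108:41--52.
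\item Wang, H. (2026). On finite Gaussian mixtures: finiteness of the number of modes and an application to NPMLE. arXiv preprint.
\end{list}

\end{document}
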